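\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\bu}{\mathbf u}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title[A nonlinear Fourier integrator]{A nonlinear Fourier integrator for the cubic Schr\"odinger equation with rough initial data and arbitrarily long time steps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The cost of a time-stepping method for a nonlinear Schr\"odinger equation grows at least linearly with the final time, and the usual error bounds grow exponentially. We show that both limitations can be removed for the defocusing cubic equation on the circle. For an initial value with $N$ Fourier modes and bounded $L^2$ norm, we compute the solution at any time $t$ to any tolerance $\eps$ with $O\big(N\log^6(N(2+|t|)/\eps)\big)$ operations. No smoothness, smallness or non-resonance condition is required. Up to logarithms, this is the cost of solving the linear equation. For data in $H^s$, $s>0$, the resulting cost is $\eps^{-1/s}+(|t|/\eps)^{1/(2s)}$ up to logarithms, and we prove a matching lower bound. For the focusing equation, in contrast, the number of Fourier coefficients that any algorithm has to read can grow exponentially with $t$.
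\end{abstract}

\maketitle

\section{Introduction}

The cubic nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{nls}
i\partial_tu=-\partial_x^2u+\mu|u|^2u,\qquad u(0)=u_0,\qquad (t,x)\in\R\times\T,\quad \T=\R/2\pi\Z,
\end{equation}
defines a global continuous flow on $L^2(\T)$, see \cite{Bou93}. For $\mu=0$ its numerical solution is trivial. One multiplies the $k$th Fourier coefficient by $\ee^{-itk^2}$, and neither the size of $t$, nor the required accuracy, nor the regularity of $u_0$ plays a role. We ask how much of this survives for $\mu\ne0$. After rescaling, we may take $\mu=2$ (defocusing) or $\mu=-2$ (focusing).

Low-regularity integrators \cite{OS18,KOS19} are a step in this direction. Kn\"oller, Ostermann and Schratz \cite{KOS19} pointed out that exact integration of the terms in the Duhamel expansion would give schemes without any loss of derivatives, but that already the first term costs $O(N^3)$ operations for $N$ modes when summed directly. They constructed an approximation that can be evaluated by the fast Fourier transform (FFT) and is of second order under two additional derivatives. Later work reached higher orders \cite{BS22,LWW26}, second order in $L^2$ for $H^{5/3}$ data \cite{CLL24}, and convergence for data in $H^s$ with any $s>0$ \cite{ORS23}. For $s\le 1/2$, the recent scheme of \cite{CLWY26} has order almost $3s/2$.

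Much less is known about long times. The experiments in \cite{KOS19} show a linear drift of mass and energy. Such a drift can be prevented \cite{JM26}, but the available error bounds for large data rest on Gronwall's lemma and grow exponentially with $t$. Bounds on longer intervals are known for weak nonlinearities \cite{FMS24}. In all these methods, the cost is at least proportional to $|t|$ and grows like a power of the inverse tolerance.

In this paper we construct an integrator for the defocusing equation which reaches any time in a single step. Let $u_0$ be a trigonometric polynomial of degree $N$ with $L^2$ norm at most $R$. We compute $u(t)$ with an error of at most $\eps$ in
\begin{equation}\label{cost}
C(R)\,NL^6\quad\text{operations},\qquad L=\log\frac{N(2+|t|)}{\eps},
\end{equation}
see Theorem~\ref{thm:main}. Numbers with $L^{O(1)}$ binary digits suffice. Thus the full Duhamel expansion, including all resonances, can be summed at essentially the cost of an FFT, to exponential accuracy and for exponentially long times.

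For general data in a ball of $H^s$, $s>0$, the only remaining error is due to the truncation of $u_0$. We show that it is of size $N^{-s}+|t|N^{-2s}$ in $L^2$. It follows that the problem has complexity
\begin{equation}\label{Nstar}
N_*=\eps^{-1/s}+(|t|/\eps)^{1/(2s)}
\end{equation}
up to logarithms, with matching upper and lower bounds (Theorem~\ref{thm:opt}). In particular, reaching the time $1/\eps$ is essentially no more expensive than reading the initial value. The sign of $\mu$ matters: for the focusing equation the complexity is at least exponential in $t$ (Theorem~\ref{thm:foc}).

The basic idea is to change the equation. Since \eqref{nls} is integrable, $u(t)$ lies on an invariant torus, on which it is obtained from $u_0$ by rotating the $n$th angle by $t\omega_n$. We reduce these numbers modulo $2\pi$ and travel from $u_0$ to $u(t)$ along the resulting short path. This path solves
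\begin{equation}\label{short}
i\partial_\rho U=\sum_{k\in\Z}f_k\,B(\cdot,\lambda_k;U),\qquad U(0)=u_0,\qquad U(1)=u(t),
\end{equation}
where $B$ is an entry of the Zakharov--Shabat monodromy matrix. The time $t$ enters only through the bounded coefficients $f_k$. The right-hand side of \eqref{short} is bounded and analytic on balls of $L^2$, so the equation is not stiff. Moreover, it is the gradient of a scalar function that can be evaluated in quasi-linear time. No inverse spectral problem has to be solved.

Integrability has been used for long-time computations before. Numerical inverse scattering is developed in \cite{TO13} for NLS on the line and in \cite{BNT23} for the periodic Korteweg--de Vries equation. Closest in spirit are the schemes of \cite{ACD24,AL26}. For the Benjamin--Ono and related equations they achieve linear error growth at a cost independent of $t$, using dense matrices and explicit solution formulas that are not available for \eqref{nls}. We are not aware of an earlier bound of the type \eqref{cost}.

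Several of our ingredients are classical. Flows generated by values of the discriminant, and their study by interpolation, go back to \cite{MT76,MV97}. Our description of the frequencies builds on the contour integrals of \cite{Kor13,KM17}. The exponential decay of spectral gaps for analytic potentials is well known \cite{DM06}; we reprove it because we need uniform constants. Multiplying polynomial transfer matrices in a binary tree is the idea of the fast nonlinear Fourier transform of Wahls and Poor \cite{WP15}. We also use the Taylor--FFT method of \cite{AD96} and reverse differentiation \cite{BS83}.

The integrator is constructed in Section~\ref{sec:con}, and its error and cost are analysed in Section~\ref{sec:conv}. Section~\ref{sec:rough} treats data in $H^s$ and proves optimality. The focusing equation is considered in Section~\ref{sec:foc}.

We end the introduction with some notation. We write $\langle k\rangle=1+|k|$ and $\|v\|_r^2=\sum_k\langle k\rangle^{2r}|\hat v_k|^2$, and $\Pi_N$ is the projection onto the modes $|k|\le N$. An \emph{operation} is an arithmetic operation, a comparison, a rounding to an integer, or an evaluation of $\exp$ or $\log$. The positive constants $c$ and $C$ depend only on $R$, and on a Sobolev index where one is present. The algorithm may use these constants.

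\section{Construction of the scheme}\label{sec:con}

Until the end of Section~\ref{sec:rough} we take $\mu=2$. We assume $\|u_0\|_0\le R$ and denote the conserved mass by $m=\|u_0\|_0^2$.

\subsection{The spectral problem}

For a pair $\bu=(u,w)\in L^2\times L^2$ and $z\in\mathbb C$, let $T(x,y,z)$ solve
\begin{equation}\label{zs}
\partial_xT=\begin{pmatrix}iz/2&u\\ w&-iz/2\end{pmatrix}T,\qquad T(y,y,z)=\Id .
\end{equation}
A single function $u$ is identified with the pair $(u,\bar u)$. We write the monodromy matrix as
\[
M(x,z)=T(x+2\pi,x,z)=\Delta(z)\,\Id+\begin{pmatrix}D&B\\ B^*&-D\end{pmatrix}.
\]
The discriminant $\Delta$ does not depend on $x$ and is invariant under translations of $\bu$. A dot denotes differentiation in $z$. From $\det M=1$ and \eqref{zs} we get
\begin{equation}\label{lax}
D^2+BB^*=\Delta^2-1,\qquad \partial_xB=izB-2uD,\qquad \partial_xB^*=-izB^*+2wD .
\end{equation}
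If $w=\bar u$ and $z$ is real, then $B^*=\bar B$, $D$ is imaginary and $\Delta$ is real.

For a function $F$ of $u$ and $w=\sum_k\check w_k\ee^{-ikx}$, we set $\nabla F=\sum_k(\partial F/\partial\check w_k)\,\ee^{ikx}$. The variation-of-constants formula gives
\begin{equation}\label{grad}
\nabla\Delta(z)=\pi B(\cdot,z).
\end{equation}

Let $0\le x-y\le2\pi$. Iterating \eqref{zs} yields $T=\sum_{j\ge0}T_j$ with $T_0=\operatorname{diag}(\ee^{iz(x-y)/2},\ee^{-iz(x-y)/2})$. Each nonzero entry of $T_j$ is an integral over $y<x_1<\dots<x_j<x$. Its integrand consists of $j$ factors $u(x_l)$ or $w(x_l)$ and of $\ee^{iz\phi}$, where $\phi$ is affine with slope $\pm1$ in each $x_l$, and $|\phi|\le\pi$. On a ball of $L^2\times L^2$ we therefore have
\begin{equation}\label{b1}
\|T_j\|\le\frac{C^j}{j!}\,\ee^{\pi|\im z|}.
\end{equation}
By the Riemann--Lebesgue lemma, $T-T_0$ and $\dot T-\dot T_0$ are $o(\ee^{\pi|\im z|})$ as $|z|\to\infty$. If the real numbers $\xi_k$ satisfy $\xi_{k+1}-\xi_k\ge c$, then Bessel's inequality for the functions $\ee^{i\xi_kx_j}$ and Minkowski's inequality in the other variables give
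\begin{equation}\label{b2}
\sum_k\|(T-T_0)(x,y,\xi_k)\|^2+\|(\dot T-\dot T_0)(x,y,\xi_k)\|^2\le C .
\end{equation}

We use the following known facts for $w=\bar u$, $u\in L^2$, rescaled to the period $2\pi$. For (S1) and (S3) see \cite{GK14}, and for (S2) see \cite{Kor05} and \cite[Section~3]{KM17}.

\begin{itemize}
\item[(S1)] The set of real $\xi$ with $|\Delta(\xi)|\ge1$ is the union of an increasing sequence of disjoint compact intervals $G_n$, $n\in\Z$, called gaps. The zeros of $\Delta$ and $\dot\Delta$ are real and simple. Those of $\dot\Delta$ are points $\lambda_n\in G_n$, one in each gap. Those of $\Delta$ are points $\nu_n$, one between $G_n$ and $G_{n+1}$ for each $n$. If $G_n$ is a point, then $M(x,\lambda_n)=(-1)^n\Id$.

\item[(S2)] Let $\gamma=\pi^{-1}\operatorname{arcosh}|\Delta|$ on the gaps and $\gamma=0$ elsewhere. Then $\int_\R\gamma=2\pi\|u\|_0^2$, and the quasi-momentum
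\[
p(z)=z+\frac1\pi\int_\R\frac{\gamma(\xi)}{\xi-z}\,\dd\xi
\]
satisfies $\cos\pi p=\Delta$, $p(\nu_n)=n+\frac12$, and $p(\xi\pm i0)=n\pm i\gamma(\xi)$ for $\xi\in G_n$.

\item[(S3)] Let $I_n=\frac1{2\pi}\int_{G_n}\gamma$. There is a real analytic diffeomorphism $\Phi:L^2\to\ell^2$, $u\mapsto(\zeta_n)$, with $|\zeta_n|^2=I_n$. For integers $r\ge1$ it restricts to a diffeomorphism from $H^r$ onto the corresponding weighted space. The discriminant depends only on $(I_n)$. The flow of $i\partial_\rho u=\nabla I_n(u)$ multiplies $\zeta_n$ by $\ee^{-i\rho}$ and fixes the other coordinates.
\end{itemize}
In particular, finite-gap potentials, for which only finitely many $I_n$ are nonzero, are smooth and dense in $L^2$. The map $\Phi$ is used only in the proofs.

Let $H=8R^2+1$, and let $\Gamma_n$ be the positively oriented boundary of the rectangle $[\nu_{n-1},\nu_n]\times[-H,H]$.

\begin{lemma}\label{lem:geo}
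For $\|u\|_0\le R$ the following holds.
\begin{itemize}
\item[(a)] We have $|\nu_n-n|\le C$. The $c$-neighbourhood of $\Gamma_n$ meets no gap, and there $|\sin\pi p|\ge c$ and $|p-n|+|\dot p|\le C$. On the horizontal sides, $|p-z|\le1/4$.
\item[(b)] We have $|\dot\Delta|\ge2$ at real points with $|\Delta|\le1/2$. Moreover, $|\ddot\Delta(\lambda_k)|\ge c$, and $|\dot\Delta(\xi)|\ge c|\xi-\lambda_k|$ for $\xi\in[\nu_{k-1},\nu_k]$.
\item[(c)] We have $\lambda_{k+1}-\lambda_k\ge c$ and $\sum_k\sin^2\pi\lambda_k\le C$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{b1}, $\Delta$ and its first two derivatives are bounded by $C$ for $|\im z|\le H+1$. Hence $|\Delta|\le1/2$ and $|\sin\pi p|\ge1/2$ on discs of a fixed radius around the points $\nu_n$. From (S2) we obtain
\[
|\sin\pi p|\ge\pi|\im p|\ge\pi|\im z|,\qquad |p-z|\le 2R^2/|\im z| .
\]
Thus $|\sin\pi p|\ge c$ near $\Gamma_n$, and $\dot p=-\dot\Delta/(\pi\sin\pi p)$ is bounded there. Integrating $\dot p$ from $\nu_n$ to $\nu_n+iH$ gives $|\nu_n-n|\le C$, and (a) follows.

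Between the gaps, (S2) gives $\dot p\ge1$, so that $|\dot\Delta|\ge\pi\sqrt{1-\Delta^2}$. By Hadamard's factorization, the derivative of $\dot\Delta/\Delta$ equals $-\sum_n(z-\nu_n)^{-2}$, which is at most $-c$ on $(\nu_{k-1},\nu_k)$. Hence $|\ddot\Delta(\lambda_k)|\ge c$ and $|\dot\Delta(\xi)|\ge c|\Delta(\xi)||\xi-\lambda_k|$. Together these bounds prove (b).

The separation in (c) follows from (a). The derivative of $\Delta-\cos\pi z$ at $\lambda_k$ is $\pi\sin\pi\lambda_k$, so the last assertion follows from \eqref{b2}.
\end{proof}

\subsection{The frequencies}

We introduce the real numbers
\begin{equation}\label{AY}
A_{kn}=\frac1{2\pi i}\oint_{\Gamma_n}\frac{p(z)-n}{(z-\lambda_k)^2}\,\dd z,\qquad
Y_{kn}=\frac1{6\pi i}\oint_{\Gamma_n}\frac{(p(z)-n)^3}{(z-\lambda_k)^2}\,\dd z,\qquad y_k=\sum_nY_{kn}.
\end{equation}

\begin{lemma}\label{lem:A}
Let $\|u\|_0\le R$.
\begin{itemize}
\item[(a)] We have $|A_{kn}|+|Y_{kn}|\le C\langle k-n\rangle^{-2}$ and $\sum_nA_{kn}=1$. For $k\ne n$ we have $A_{kn}\le0$ and $|A_{kn}|+|Y_{kn}|\le CI_n$.
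\item[(b)] Let also $\|\tilde u\|_0\le R$, and let $d_n$ be the maximum of $|\Delta-\tilde\Delta|$ within distance one of the $n$th rectangle. If $\sup_nd_n\le c$, then
\[
|A_{kn}-\tilde A_{kn}|+|Y_{kn}-\tilde Y_{kn}|\le C(d_k+d_n)\langle k-n\rangle^{-2}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
The first bound holds because $|z-\lambda_k|\ge c\langle k-n\rangle$ on $\Gamma_n$. For $k\ne n$, shrinking the contour to the gap gives
\[
A_{kn}=-\frac1\pi\int_{G_n}\frac{\gamma(\xi)\,\dd\xi}{(\xi-\lambda_k)^2},\qquad
Y_{kn}=\frac1{3\pi}\int_{G_n}\frac{\gamma(\xi)^3\,\dd\xi}{(\xi-\lambda_k)^2},
\]
and $\gamma\le C$. To compute $A_{kk}$, insert the formula for $p$ from (S2). The integral over $G_k$ contributes zero, as one sees by enlarging the contour. The rest of $p$ is holomorphic inside $\Gamma_k$ and contributes its derivative at $\lambda_k$, which is $1-\sum_{n\ne k}A_{kn}$. This proves (a).

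In (b), $\tilde p$ is holomorphic near $\Gamma_n$. Since $|\sin\pi p|\ge c$, we have $\tilde p=\pm p+2j+O(d_n)$ along $\Gamma_n$, with a fixed sign and a fixed integer $j$. On the upper side both functions are within $1/4$ of $z$. Hence $|\tilde p-p|\le Cd_n$ on $\Gamma_n$, and $\Gamma_n$ encloses $\tilde G_n$ and no other gap of $\tilde u$. Furthermore, $|\dot\Delta(\tilde\lambda_k)|\le Cd_k$, so $|\tilde\lambda_k-\lambda_k|\le Cd_k$ by Lemma~\ref{lem:geo}(b). Now compare the integrands in \eqref{AY}.
\end{proof}

Fix $\alpha=\alpha(R)\in(0,1)$ with $\alpha A_{kk}\le1$ for all $k$. The matrix $\Id-\alpha A$ has nonnegative entries and row sums $1-\alpha$. Therefore $A$ is invertible on $\ell^\infty$, and
\begin{equation}\label{inv}
A^{-1}=\alpha\sum_{j\ge0}(\Id-\alpha A)^j
\end{equation}
has nonnegative entries and row sums one. For the section $A^K=(A_{kn})_{|k|,|n|\le K}$, the row sums of $\Id-\alpha A^K$ are at most $1-\alpha$, and the inverse again has norm at most one.

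\begin{lemma}\label{lem:interp}
With $e_k=-\pi B(\cdot,\lambda_k)/(2\ddot\Delta(\lambda_k))$ and $b=B/\sin\pi p$ we have
\[
\nabla I_n=\frac1{4\pi i}\oint_{\Gamma_n}b\,\dd z=\sum_kA_{kn}e_k,\qquad
\frac1{4\pi i}\oint_{\Gamma_n}(p-n)^2b\,\dd z=\sum_kY_{kn}e_k .
\]
\end{lemma}

\begin{proof}
We have $I_n=-\frac1{4\pi i}\oint_{\Gamma_n}p\,\dd z$, and $\nabla p=-b$ by \eqref{grad}. This is the first identity. On the boundary of the square $|\re z|,|\im z|\le j+\frac12$, we have $|\dot\Delta|\ge c\,\ee^{\pi|\im z|}$ for large $j$, so that $B/\dot\Delta$ tends uniformly to zero as $j\to\infty$. The residue theorem gives
\[
\frac{B(x,z)}{\dot\Delta(z)}=\sum_k\frac{B(x,\lambda_k)}{\ddot\Delta(\lambda_k)(z-\lambda_k)},\qquad\text{that is,}\qquad
b=2\dot p\sum_k\frac{e_k}{z-\lambda_k}.
\]
By \eqref{b2} the series converges absolutely and uniformly on $\Gamma_n$. Insert it into the two integrals and integrate by parts.
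\end{proof}

\begin{lemma}\label{lem:freq}
Let $u_0\in L^2$, and let $A$ and $y$ be computed from $u_0$. The solution of \eqref{nls} satisfies $\zeta_n(t)=\ee^{-it\omega_n}\zeta_n(0)$, where
\begin{equation}\label{omega}
\omega_n=n^2+4m+\beta_n,\qquad A\beta=y,\qquad \|\beta\|_\infty\le C .
\end{equation}
\end{lemma}

\begin{proof}
First let $u$ be a finite-gap potential. Put $a=D/(i\sin\pi p)$ and $b^*=B^*/\sin\pi p$. By (S1), the functions $a,b,b^*$ are holomorphic for large $|z|$. On the squares from the previous proof they tend to $1,0,0$, so they have Laurent expansions at infinity. By \eqref{lax},
\[
a^2=1+bb^*,\qquad \partial_xb=izb-2iua,\qquad \partial_xb^*=-izb^*+2i\bar ua .
\]
Comparing coefficients gives $a=1+2|u|^2z^{-2}+O(z^{-3})$ and
\[
b=\frac{2u}{z}-\frac{2i\partial_xu}{z^2}+\frac{-2\partial_x^2u+4|u|^2u}{z^3}+O(z^{-4}).
\]
Moreover, $p^2=z^2-4m+O(z^{-1})$ by (S2). Integration over a large circle yields
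\[
u=\sum_n\frac1{4\pi i}\oint_{\Gamma_n}b\,\dd z,\qquad
-\partial_x^2u+2|u|^2u-4mu=\sum_n\frac1{4\pi i}\oint_{\Gamma_n}p^2b\,\dd z .
\]
Write $p^2=n^2+2n(p-n)+(p-n)^2$. The function $(p-n)/\sin\pi p$ takes equal values on the two sides of $G_n$, so it is holomorphic inside $\Gamma_n$ and the middle term contributes nothing. By Lemma~\ref{lem:interp}, the last term contributes $\sum_ky_ke_k=\sum_n\beta_n\nabla I_n$. Hence
\[
-\partial_x^2u+2|u|^2u=\sum_n\omega_n\nabla I_n ,
\]
where the sum is finite. The $\omega_n$ depend only on the discriminant, so (S3) proves the assertion for finite-gap data.

By Lemma~\ref{lem:A}(b), $\beta\in\ell^\infty$ depends continuously on $u_0\in L^2$. The general case follows by density and the continuity of $\Phi$ and of the flow.
\end{proof}

\subsection{A non-stiff equation for $u(t)$}

From now on, the points $\lambda_k$ are those of $u_0$ and are kept fixed. For a bounded real sequence $f$ and an arbitrary pair $\bu$, we define
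\begin{equation}\label{Z}
Z(\bu)=\sum_kf_kB(\cdot,\lambda_k;\bu).
\end{equation}

\begin{lemma}\label{lem:Z}
The series \eqref{Z} converges in $L^2$. The map $Z:L^2\times L^2\to L^2$ is holomorphic. On each ball, its norm and its Lipschitz constant are at most $C\|f\|_\infty$, where $C$ depends on $R$ and the radius. The same holds with $B^*$ in place of $B$.
\end{lemma}

\begin{proof}
By \eqref{b2} and Lemma~\ref{lem:geo}(c), we can write $M(0,\lambda_k)=\pm\Id+E_k$ with $\sum_k\|E_k\|^2\le C$. For $0\le x\le2\pi$ we have $M(x,z)=T(x,0,z)M(0,z)T(x,0,z)^{-1}$, and $\det T=1$. Consequently,
\[
B(x,\lambda_k)=(E_k)_{12}\,\ee^{i\lambda_kx}+O\big(\|E_k\|\,\|(T-T_0)(x,0,\lambda_k)\|\big).
\]
We apply Bessel's inequality to the first term, and the Cauchy--Schwarz inequality with \eqref{b2} to the second. This gives
\begin{equation}\label{Zb}
\|Z(\bu)\|_0^2\le C\sum_kf_k^2\,\|E_k\|^2 .
\end{equation}
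Thus the partial sums converge and are uniformly bounded on balls. They are holomorphic, hence so is their limit, and Cauchy's estimate gives the Lipschitz bound. The proof for $B^*$ is the same.
\end{proof}

\begin{proposition}\label{prop:short}
Let $\theta$ be a bounded sequence with $\theta_n\equiv t\omega_n$ modulo $2\pi$, and put
\begin{equation}\label{f}
f_k=-\frac{\pi\,(A\theta)_k}{2\ddot\Delta(\lambda_k)} .
\end{equation}
Then $\|f\|_\infty\le C\|\theta\|_\infty$. The solution of $i\partial_\rho U=Z(U)$, $U(0)=u_0$, is global, has the same discriminant and mass as $u_0$, and satisfies $U(1)=u(t)$.
\end{proposition}

\begin{proof}
The bound on $f$ follows from Lemmas~\ref{lem:geo}(b) and \ref{lem:A}(a). Define $U(\rho)$ by giving it the coordinates $\ee^{-i\rho\theta_n}\zeta_n(0)$. Then $U(1)=u(t)$ by Lemma~\ref{lem:freq}. Since $\theta$ is bounded, $U$ is continuously differentiable in $L^2$, and
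\[
i\partial_\rho U=\lim_{j\to\infty}\sum_{|n|\le j}\theta_n\nabla I_n(U).
\]
The discriminant is constant along $U$, and hence so are $\lambda_k$, $A$ and the mass. By Lemma~\ref{lem:interp}, the $j$th sum is the series \eqref{Z}, with $\theta$ truncated to $|n|\le j$ in \eqref{f}. These coefficients converge boundedly to $f_k$, so the limit is $Z(U)$ by \eqref{Zb}. Uniqueness follows from Lemma~\ref{lem:Z}.
\end{proof}

The next lemma shows that only about $N$ modes take part in the evolution, however large $t$ is.

\begin{lemma}\label{lem:decay}
Let $u_0$ be a trigonometric polynomial of degree at most $N$, and let $\|\theta\|_\infty\le5$. Put $|v|_\sigma^2=\sum_k\ee^{2\sigma|k|}|\hat v_k|^2$. There is $\sigma\in[c/N,1/N]$ such that, for $0\le\rho\le1$,
\[
|U(\rho)|_\sigma+|Z(U(\rho))|_\sigma\le C,\qquad
I_k+\sup_x|B(x,\lambda_k;U(\rho))|\le C\ee^{-\sigma|k|}.
\]
Moreover, $\rho\mapsto Z(U(\rho))\in L^2$ extends holomorphically, with bound $C$, to the complex $c$-neighbourhood of $[0,1]$.
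\end{lemma}

\begin{proof}
The map $Z$ commutes with real translations. Since it is holomorphic, it also commutes with translations by complex $y$, $|\im y|\le\sigma$, on pairs with finite norm $|\cdot|_\sigma$. This norm is equivalent to $\|v(\cdot+i\sigma)\|_0+\|v(\cdot-i\sigma)\|_0$. Therefore the bounds of Lemma~\ref{lem:Z} hold in $|\cdot|_\sigma$, with constants independent of $\sigma$.

It follows that there is $\rho_0=\rho_0(R)>0$ such that $|U(\rho)|_\sigma\le2R$ implies $|U|_\sigma\le4R$ on $[\rho,\rho+\rho_0]$. On this interval, conservation of mass gives
\[
|U|_{\sigma/2}^2\le\|U\|_0\,|U|_\sigma\le4R^2 .
\]
Initially $|u_0|_{1/(2N)}\le2R$. Halving $\sigma$ a total of $\lceil1/\rho_0\rceil$ times proves the first estimate.

Now let $B(x)=B(x,\lambda_k;U(\rho))$. For real $x$, \eqref{lax} gives $|B|^2=|D|^2+\Delta(\lambda_k)^2-1\ge|D|^2$, and hence
\[
|\partial_xB-i\lambda_kB|\le2|U||B| .
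\]
So either $B\equiv0$, or $B$ has no real zero, $\sup|B|\le C\inf|B|$, and the winding number $\varkappa$ of $B$ satisfies $|\varkappa-\lambda_k|\le2R$. Consider the second case. For complex $y$, the value $B(x+y)$ is the monodromy entry of the pair translated by $y$. By \eqref{b1}, $B$ is thus holomorphic and bounded by $C$ in the strip $|\im x|<\sigma$, uniformly in $k$. By Jensen's formula, the mean value of $\log|B(\cdot+i\eta)|$ is convex in $\eta$ and has slope $-\varkappa$ at $\eta=0$. Hence $\inf|B|\le C\ee^{-\sigma|\varkappa|}\le C\ee^{-\sigma|k|}$. On $G_k$ we have $\sinh^2\pi\gamma\le\Delta(\lambda_k)^2-1\le|B|^2$, which also bounds $I_k$.

For the last assertion, solve the holomorphic system $i\partial_\rho U=\sum_k f_kB$, $-i\partial_\rho W=\sum_k f_kB^*$ for the pair $(U,W)$ in complex time, starting from any real $\rho$, and use Lemma~\ref{lem:Z}.
\end{proof}

\subsection{Computation of the discriminant}

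Let $K\ge C$ and $q\ge\log_2K$ be integers, and let $\Omega=\{|\re z|\le2K,\ |\im z|\le H+1\}$.

\begin{lemma}\label{lem:fast}
Let $u,w$ be trigonometric polynomials of degree at most $K$ with $\|u\|_0,\|w\|_0\le R+2$. After a precomputation with $O(Kq^3)$ operations, one obtains for any $z\in\Omega$, with $O(q)$ further operations, a number $\Delta_q(z)$ such that
\[
|\Delta_q(z)-\Delta(z)|\le CK2^{-q}.
\]
For fixed $z$, it is computed from the Fourier coefficients of $u,w$ and from constants by a fixed sequence of additions and multiplications.
\end{lemma}

\begin{proof}
Let $J\in[4K,8K)$ be a power of two, $h=2\pi/J$ and $x_j=jh$. We write $z=J\cos\varphi$. A polynomial in $z$ is then a trigonometric polynomial in $\varphi$, and we store it by its Fourier coefficients.

\emph{Local transfer matrices.} The Taylor coefficients of $u$ and $w$ up to order $q$ at all points $x_j$ are obtained with $O(q)$ FFTs of length $J$. Let $\sum_l\Lambda_{j,l}\xi^l$ be the Taylor series of the matrix in \eqref{zs} at $x=x_j+h\xi$. Then $T(x_j+h\xi,x_j,z)=\sum_lT_{j,l}\xi^l$, where
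\[
T_{j,0}=\Id,\qquad (l+1)T_{j,l+1}=h\sum_{l'\le l}\Lambda_{j,l'}T_{j,l-l'} .
\]
The matrix $P_j=\sum_{l\le q}T_{j,l}$ is a polynomial of degree at most $q$ in $z$ and costs $O(q^3)$ operations. For complex $|\xi|\le2$ we have $|u|+|w|\le C\sqrt K$ at $x_j+h\xi$. For $z\in\Omega\cup[-J,J]$ we have $h|z|\le C$. Hence $T(x_j+h\xi,x_j,z)$ is bounded by $C$, and Cauchy's estimate yields
\[
\|P_j(z)-T(x_{j+1},x_j,z)\|\le C2^{-q}.
\]

\emph{The product.} By \eqref{b1}, products of consecutive exact factors are bounded by $C$ for these $z$. Expanding in the errors, we see that any product of consecutive $P_j$ differs from the exact one by at most $C\big((1+C2^{-q})^J-1\big)\le CK2^{-q}$. We form $P_{J-1}\cdots P_0$ in a binary tree and multiply by FFT. Each of the $\log_2J$ levels costs $O(Jq\log(Jq))$ operations, which gives $O(Kq^3)$ in total. Half the trace of the product is a trigonometric polynomial $S(\varphi)$ of degree at most $Jq$. It is bounded by $C$ for real $\varphi$.

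\emph{Evaluation.} We tabulate the first $C'q$ derivatives of $S$ on a uniform grid of $O(Jq)$ points by FFT, again with $O(Kq^3)$ operations. A point $z\in\Omega$ corresponds to a value of $\varphi$ within distance $C/J$ of a grid point. By Bernstein's inequality, the $l$th term of the Taylor series about that grid point is at most $C(Cq)^l/l!$. If $C'$ is large, the terms with $l>C'q$ sum to at most $2^{-q}$. We let $\Delta_q(z)$ be the sum of the remaining terms.
\end{proof}

\subsection{The nonlinear Fourier integrator}\label{sec:alg}

Let $N\ge1$, $t\in\R$ and $0<\eps\le1/2$, and let $L$ be given by \eqref{cost}. With a parameter $\kappa\ge1$ we set
\[
\delta=\ee^{-\kappa L},\qquad K=\lceil C_0\kappa NL\rceil,\qquad q=\lceil C_0\kappa L\rceil .
\]
The constant $C_0=C_0(R)$ is chosen so large that
\begin{equation}\label{par}
K^22^{-q}\le\delta,\qquad \sum_{|k|\ge K}\ee^{-\sigma|k|}\le\delta
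\end{equation}
for $\sigma$ as in Lemma~\ref{lem:decay}. Computed quantities carry a tilde. The scheme has four steps, whose details are given in the next section.

\smallskip\noindent
\emph{Step 1.} Compute $\lambda_k$ and $\ddot\Delta(\lambda_k)$ for $|k|\le K$, and the values of $p$ at quadrature nodes on $\Gamma_n$ for $|n|\le K$.

\smallskip\noindent
\emph{Step 2.} Put $y^K_k=\sum_{|n|\le K}Y_{kn}$ and solve $A^K\beta^K=y^K$ by the iteration $\beta\leftarrow\beta+\alpha(y^K-A^K\beta)$.

\smallskip\noindent
\emph{Step 3.} Choose integers $j_n$ such that $\tilde\theta_n=t(n^2+4m+\tilde\beta_n)-2\pi j_n$ satisfies $|\tilde\theta_n|\le4$. Compute $\tilde f_k$, $|k|\le K$, from \eqref{f} with $A^K$ in place of $A$.

\smallskip\noindent
\emph{Step 4.} On trigonometric polynomials of degree $K$, let
\[
\tilde F=\frac1\pi\sum_{|k|\le K}\tilde f_k\,\Delta_q(\tilde\lambda_k),\qquad \tilde Z=\nabla\tilde F .
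\]
Integrate $i\partial_\rho V=\tilde Z(V)$, $V(0)=u_0$, up to $\rho=1$ by Gauss collocation with $q$ stages, $q$ fixed-point iterations per step, and a step size $\tau$ that depends only on $R$. The result is the numerical solution $u^*$.

\section{Convergence analysis}\label{sec:conv}

\begin{theorem}\label{thm:main}
Let $\mu=2$, $R>0$ and $r\ge0$. There are constants $\kappa$ and $C$, depending only on $R$ and $r$, with the following property. Let $u_0$ be a trigonometric polynomial of degree at most $N$ with $\|u_0\|_0\le R$, and let $t\in\R$ and $0<\eps\le1/2$. Then the scheme of Section~\ref{sec:alg} uses at most $CNL^6$ operations, where $L=\log(N(2+|t|)/\eps)$, and
\[
\|u^*-u(t)\|_r\le\eps .
\]
This remains true if all numbers, including the input, are rounded to $CL^{O(1)}$ binary digits. The exponent is an absolute constant.
\end{theorem}

\begin{proof}
The constants in the error estimates below do not depend on $\kappa$. We take $\kappa$ so large that $\delta_1=(1+|t|)K^2\delta$ is as small as needed.

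\emph{Step 1.} Lemma~\ref{lem:fast} provides $\Delta$ with error $C\delta$. The $q$-point trapezoidal rule for Cauchy's formula provides $\dot\Delta$ and $\ddot\Delta$ at real points with the same accuracy, at a cost of $O(q^2)$ per value.

The zeros of $\Delta$ are separated by $c$. We locate them on a grid of fixed mesh size and refine by bisection. We then find the zero of $\dot\Delta$ between two consecutive ones, again by bisection. By Lemma~\ref{lem:geo}(b), a computed sign can be wrong only within distance $C\delta$ of the zero. So $O(q)$ bisections give each zero with error $C\delta$. Moving the contours to the computed points $\tilde\nu_n$ does not change the integrals \eqref{AY}.

On the upper side of a contour, $p$ is the unique solution of $\cos\pi p=\Delta$ within distance $1/2$ of $z$. From there we continue $p$ along the contour in steps of a fixed small length. This is well conditioned by Lemma~\ref{lem:geo}(a). It also determines the labels $n$, since $p(\nu_n)=n+\frac12$.

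We divide each contour into a bounded number of short segments and use $q$ Gauss nodes on each. The integrands in \eqref{AY} are holomorphic and bounded in a $c$-neighbourhood of the contour. The quadrature sums therefore represent every $A_{kn}$ and $Y_{kn}$ with error $C\delta$. This step costs $O(Kq^3)$ operations.

\emph{Step 2.} We have $|z-n|\le C$ on $\Gamma_n$ and $|\lambda_k-k|\le C$. Entries with $|k-n|\le4C$ are computed directly. For the others we use
\[
\frac1{(z-\lambda_k)^2}=\sum_{j\ge0}(j+1)\frac{\big((\lambda_k-k)-(z-n)\big)^j}{(n-k)^{j+2}} .
\]
Truncation at $j=q$ causes an error of at most $Cq2^{-q}\le C\delta$. After expanding the powers, the product of $A^K$ with a vector becomes a sum of $O(q^2)$ discrete convolutions, multiplied on both sides by diagonal matrices. With the FFT it costs $O(Kq^3)$ operations, and for a bounded vector its error in the maximum norm is at most $CK\delta$. The vector $y^K$ is computed in the same way.

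The iteration contracts by the factor $1-\alpha$. Hence $O(q)$ iterations, with $O(Kq^4)$ operations in total, give $\beta^K$ with error $CK\delta$. For $|k|\le K$, Lemmas~\ref{lem:A}(a) and \ref{lem:decay} and \eqref{par} show that
\[
\big|\big(A^K(\beta-\beta^K)\big)_k\big|=\Big|\sum_{|n|>K}(Y_{kn}-A_{kn}\beta_n)\Big|\le C\sum_{|n|>K}I_n\le C\delta .
\]
Thus $|\tilde\beta_n-\beta_n|\le CK\delta$ for $|n|\le K$.

\emph{Step 3.} For $|n|\le K$ put $\theta_n=t\omega_n-2\pi j_n$, with the integers $j_n$ chosen by the algorithm. For $|n|>K$ let $\theta_n\in[-\pi,\pi)$ be congruent to $t\omega_n$. Then $|\tilde\theta_n-\theta_n|\le C|t|K\delta$ for $|n|\le K$, and $\|\theta\|_\infty\le5$. Let $f$, $Z$ and $U$ be given by Proposition~\ref{prop:short} for this $\theta$. The terms of $(A\theta)_k$ with $|n|>K$ are again $O(\delta)$ in total, so
\[
|\tilde f_k-f_k|\le C(1+|t|)K\delta,\qquad |k|\le K .
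\]

\emph{Step 4.} By Lemma~\ref{lem:fast}, $\tilde F$ is a polynomial in the Fourier coefficients of $(u,w)$ that is evaluated with $O(Kq^3)$ additions and multiplications. By the theorem of Baur and Strassen \cite{BS83}, all its first partial derivatives can be computed together with a constant multiple of this number of operations, by applying the chain rule backwards through the computation. So one evaluation of $\tilde Z$ costs $O(Kq^3)$.

Let $F_K=\pi^{-1}\sum_{|k|\le K}f_k\Delta(\lambda_k)$, and let $Z_K$ be the corresponding partial sum of \eqref{Z}. By \eqref{grad}, the gradient of $F_K$ on polynomials of degree $K$ is $\Pi_KZ_K$. On the complex ball of Lemma~\ref{lem:fast} we have $|\tilde F-F_K|\le C\delta_1$. Cauchy's estimate gives
\[
\|\tilde Z(V)-\Pi_KZ_K(V)\|_0\le C\delta_1\qquad\text{for } V=\Pi_KV,\quad \|V\|_0\le R+1 .
\]
By Lemma~\ref{lem:Z}, $Z_K$ is Lipschitz on this ball, uniformly in $K$. By Lemma~\ref{lem:decay} and \eqref{par}, $\|\Pi_KZ_K(U)-Z(U)\|_0\le C\delta$ along the exact path. For such $V$ and $0\le\rho\le1$ we conclude that
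\begin{equation}\label{cons}
\|\tilde Z(V)-Z(U(\rho))\|_0\le C_1\|V-U(\rho)\|_0+C\delta_1 .
\end{equation}

Let $g_1,\dots,g_q$ be the Gauss nodes on $[0,1]$, and put $g_{q+1}=1$. Let $a_{jl}$ be the integral of the $l$th Lagrange polynomial over $[0,g_j]$. Gauss quadrature integrates the squared norm of an interpolation polynomial exactly, so
\begin{equation}\label{gauss}
\Big\|\sum_la_{jl}v_l\Big\|_0\le\max_l\|v_l\|_0 .
\end{equation}
One step of the method, starting from an approximation $V$ of $U(\rho)$, reads
\[
V_j^{(0)}=V,\qquad V_j^{(n+1)}=V-i\tau\sum_{l=1}^qa_{jl}\tilde Z\big(V_l^{(n)}\big),\qquad 1\le j\le q+1,
\]
and its result is $V^{(q)}_{q+1}$. We fix $\tau=\tau(R)$ with $1/\tau\in\mathbb N$ so small that $\tau C_1\le1/2$, that $U$ moves by at most $1/4$ in one step, and that $2\tau$ is less than the radius of analyticity in Lemma~\ref{lem:decay}.

On $[\rho,\rho+\tau]$, the function $Z(U)$ is then within $C2^{-q}$ of a polynomial of degree $q-1$. By \eqref{gauss}, the exact values $U(\rho+g_j\tau)$ satisfy the collocation equations for $Z$ up to a defect $C\delta$. Let
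\[
E=\|V-U(\rho)\|_0,\qquad E^{(n)}=\max_j\|V_j^{(n)}-U(\rho+g_j\tau)\|_0 .
\]
From \eqref{cons} and \eqref{gauss} we obtain
\[
E^{(0)}\le E+\tfrac14,\qquad E^{(n+1)}\le E+\tfrac12E^{(n)}+C\delta_1 .
\]
As long as $E\le1/4$, all iterates stay in the ball of radius $R+1$, and $E^{(q)}\le2E+C\delta_1$. Initially $E=0$, and the number of steps depends only on $R$. Since $U(1)=u(t)$, it follows that $\|u^*-u(t)\|_0\le C\delta_1$.

The degree of $u^*$ is at most $K$. Using Lemma~\ref{lem:decay} for the modes $|k|>K$, we get
\[
\|u^*-u(t)\|_r\le C\langle K\rangle^r\delta_1\le C\kappa^{r+2}\,\ee^{(2r+5-\kappa)L}.
\]
As $L\ge1$, this is at most $\ee^{-L}\le\eps$ for a large $\kappa=\kappa(R,r)$. Step 4 needs $O(q^2)$ evaluations of $\tilde Z$ and dominates the cost, which is $O(Kq^5)=O(NL^6)$.

\emph{Rounding.} The above estimates tolerate an additional error $\delta$ in every output of the subroutines for $\Delta_q$, $\tilde Z$, $m$, $\tilde\theta$, the Gauss coefficients and the convolutions. The decisions in Steps 1 and 3 were made with a margin.

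If sums are formed in binary trees, each of these subroutines has depth $L^{O(1)}$. Its exact intermediate values, and the reciprocals of its divisors, are bounded by $2^{L^{O(1)}}$. In Lemma~\ref{lem:fast} this holds because all partial products are bounded for real $\varphi$. For the reverse differentiation it then follows from the chain rule and the bound on the depth. A rounding error is therefore amplified by at most $2^{L^{O(1)}}$, and $L^{O(1)}$ digits suffice.
\end{proof}

Taking $r=1$, we see in particular that mass and energy are reproduced to any prescribed tolerance, at a cost that is polylogarithmic in $t$.

\section{Rough initial data and optimality}\label{sec:rough}

Let $s>0$ and $\mathcal B=\{u_0:\|u_0\|_s\le R\}$. For data in $\mathcal B$ we apply the scheme to $\Pi_Nu_0$.

The set $\mathcal B$ is compact in $L^2$. The set of all sequences $(\ee^{i\theta_n}\zeta_n)$ with $\zeta\in\Phi(\mathcal B)$ is compact in $\ell^2$. By (S3), $\Phi^{-1}$ is Lipschitz on the latter set, and $\Phi$ is Lipschitz on its preimage. This preimage contains all solutions with data in $\mathcal B$, for all times.

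\begin{theorem}\label{thm:trunc}
Let $\mu=2$ and $u_0\in\mathcal B$, and let $u_N$ be the solution with initial value $\Pi_Nu_0$. Then
\[
\|u(t)-u_N(t)\|_0\le C\big(N^{-s}+|t|N^{-2s}\big)\qquad\text{for all }t\in\R,\ N\ge1 .
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:freq} and the Lipschitz bounds, the error is at most
\[
C\|u_0-\Pi_Nu_0\|_0+C|t|\sup_n|\omega_n(u_0)-\omega_n(\Pi_Nu_0)| .
\]
The two masses differ by at most $R^2N^{-2s}$. In view of Lemma~\ref{lem:A}(b), \eqref{inv} and the boundedness of $\beta$, it remains to show that
\begin{equation}\label{quad}
|\Delta(z;u_0)-\Delta(z;\Pi_Nu_0)|\le CN^{-2s}\qquad\text{for }|\im z|\le H+1 .
\end{equation}

The part of $\Delta$ of degree $j$ in $\bu$ is given by a symmetric $j$-linear form. Its norm on $L^2\times L^2$ is at most $C^j/j!$, as in \eqref{b1}. The form is translation invariant. It therefore vanishes if one argument has only frequencies $|k|>N$ and all others have only frequencies $|k|\le N/j$.

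By telescoping, the degree $j$ part of the difference in \eqref{quad} is a sum of $j$ terms with one argument $(1-\Pi_N)\bu_0$. Telescoping once more, we get at most $j^2$ terms in which a second argument is restricted to $|k|>N/j$. Their sum is at most $j^2(C^j/j!)\,N^{-s}(N/j)^{-s}$. Summation over $j$ proves \eqref{quad}.
\end{proof}

For the lower bounds we admit every deterministic procedure that reads Fourier coefficients of $u_0$ one at a time. Each choice may depend on the values read before, and the processing of these values is unrestricted. We call the procedure \emph{$\eps$-accurate at time $t$} if its output is within $L^2$ distance $\eps$ of $u(t)$ for every $u_0\in\mathcal B$.

\begin{theorem}\label{thm:opt}
Let $\mu=2$ and $s,R>0$. There are $\eps_0,c,C>0$ such that the following holds for all $0<\eps\le\eps_0$ and $t\in\R$, with $N_*$ given by \eqref{Nstar}.
\begin{itemize}
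\item[(a)] There is an $\eps$-accurate algorithm that uses at most $CN_*\log^6N_*$ operations.
\item[(b)] Every $\eps$-accurate algorithm reads at least $cN_*$ coefficients for some $u_0\in\mathcal B$.
\end{itemize}
\end{theorem}

\begin{proof}
Part (a) follows from Theorems~\ref{thm:main} and \ref{thm:trunc} with $N=\lceil CN_*\rceil$, since then $L\le C\log N_*$.

For (b), suppose that at most $n$ coefficients are read for every input. For the input $0$, some mode $1\le k\le n+1$ is not read. The input $R\langle k\rangle^{-s}\ee^{ikx}$ then produces the same output. Conservation of mass gives $2\eps\ge R\langle k\rangle^{-s}$, so that
\begin{equation}\label{low1}
n\ge c\,\eps^{-1/s}.
\end{equation}

Next consider the constant input $a=R/2$. For it, $p(z)=\sqrt{z^2-4a^2}$ and $|\zeta_0|=a$. Some mode $k\in[n+1,2n+1]$ is not read. Hence all inputs
\[
\tilde u_0=a+\eta\,\ee^{ikx},\qquad 0\le\eta\le\eta_k=\tfrac R2\langle k\rangle^{-s},
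\]
produce the same output. By \eqref{low1}, $\eta_k\le C\eps$, and $k$ is large if $\eps_0$ is small.

The discriminant of the pair $(a+\eta\ee^{ikx},a+\eta\ee^{-ikx})$ is entire in $\eta$. It is even in $\eta$, as a translation by $\pi/k$ shows. As $k\to\infty$ it tends to the discriminant of $a$, locally uniformly in $(z,\eta)$, by the Riemann--Lebesgue lemma for the iterated integrals and \eqref{b1}. In the notation of Lemma~\ref{lem:A}(b), the maximum principle in $\eta$ gives $d_j\le C\eta^2$ for all $j$, and $d_j/\eta^2\to0$ as $k\to\infty$ for each fixed $j$, uniformly in $\eta$. We have
\[
\tilde\beta-\beta=A^{-1}\big(\tilde y-y-(\tilde A-A)\tilde\beta\big),
\]
and $A^{-1}$ is a fixed matrix with summable rows. Dominated convergence gives $|\tilde\beta_0-\beta_0|\le\eta^2$ for large $k$. The masses differ by $\eta^2$, so
\[
3\eta^2\le\tilde\omega_0-\omega_0\le5\eta^2 .
\]

The two solutions at time $t$ are within $2\eps$ of each other. As long as $5|t|\eta^2\le1$, we obtain
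\[
a|t|\eta^2\le a\big|\ee^{-it(\tilde\omega_0-\omega_0)}-1\big|\le|\tilde\zeta_0(t)-\zeta_0(t)|+|\tilde\zeta_0(0)-\zeta_0(0)|\le C\eps .
\]
For small $\eps_0$ this excludes $5|t|\eta^2=1$, so the estimate holds up to $\eta=\eta_k$. It gives $n\ge c(|t|/\eps)^{1/(2s)}$. Together with \eqref{low1}, this proves (b).
\end{proof}

\section{The focusing equation}\label{sec:foc}

Theorem~\ref{thm:opt} does not extend to $\mu=-2$. The reason is that two unread high modes can trigger the modulational instability of a plane wave.

\begin{theorem}\label{thm:foc}
Let $\mu=-2$, $s>0$ and $R\ge1$. There are $\eps_0,t_0>0$ such that, for $t\ge t_0$, every algorithm that is $\eps_0$-accurate at time $t$ reads at least $\frac15\ee^{t/(2s+4)}$ coefficients for some $u_0\in\mathcal B$.
\end{theorem}

\begin{proof}
Let $a=1/\sqrt2$ and write $u=\ee^{it}(a+v)$. Then
\[
\partial_tv=i\partial_x^2v+i(v+\bar v)+\mathcal N(v),\qquad \mathcal N(v)=\mathcal N_2(v)+2i|v|^2v,\qquad \mathcal N_2(v)=2ia(2|v|^2+v^2).
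\]
We work in the algebra norm $\|v\|=\sum_j|\hat v_j|$. With $v=P+iQ$ and $P,Q$ real, the linear part reads
\[
\partial_t\hat P_j=j^2\hat Q_j,\qquad \partial_t\hat Q_j=(2-j^2)\hat P_j .
\]
The unstable coordinate $\ell(v)=\hat P_1+\hat Q_1$ grows like $\ee^t$. On its kernel, the linear flow has norm at most $C(1+t)$ for $t\ge0$. The modes $|j|\ge2$ oscillate with frequency $\Omega_j=|j|\sqrt{j^2-2}$.

Let $X=\ee^{t/(2s+4)}$, and suppose that fewer than $X/5$ coefficients are read for the input $a$. For large $t$ there are then two unread modes $k,k+1$ with $X/2\le k\le X$. We choose
\[
v(0)=\eta\big(\ee^{ikx}+\ee^{i(k+1)x}\big),\qquad \eta^2=\chi_0k\,\ee^{-t},
\]
with a small fixed $\chi_0>0$, and put $\chi(\xi)=\eta^2\ee^\xi/k$. Then $\chi(t)=\chi_0$. Both $k^{s+1}\eta$ and $t\eta$ tend to zero as $t\to\infty$. In particular, $a+v(0)\in\mathcal B$.

The solution of the linear equation is, uniformly in $\xi$,
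\[
v_1(\xi)=\eta\big(\ee^{i(kx-\Omega_k\xi)}+\ee^{i((k+1)x-\Omega_{k+1}\xi)}\big)+O(\eta k^{-2}).
\]
Hence $\ell(\mathcal N_2(v_1))=4a\eta^2\ee^{-i(\Omega_{k+1}-\Omega_k)\xi}+O(\eta^2k^{-2})$, where $\Omega_{k+1}-\Omega_k=2k+O(1)$. Let $v_2$ solve the linear equation with source $\mathcal N_2(v_1)$ and zero initial value. Integrating the equation for $\ell(v_2)$ explicitly, we find for large $t$
\[
|\ell(v_2(t))|\ge c\chi_0,\qquad \|v_2(\xi)\|\le C\chi(\xi)+C\eta^2(1+\xi)^2 .
\]

Let $v_3=v-v_1-v_2$. As long as $\|v_3\|\le\chi$ and $\xi\le t$, we have
\[
\|\mathcal N(v)-\mathcal N_2(v_1)\|\le C\big(\eta^3(1+\xi)^4+\eta\chi+\chi^2\big).
\]
The linear flow is bounded by $C\ee^\xi$, so Duhamel's formula gives
\[
\|v_3(\xi)\|\le C\big(k\eta+t\eta+\chi_0\big)\chi(\xi).
\]
For small $\chi_0$ and large $t$, this closes the bootstrap on $[0,t]$. Since $\ell(v_1)=0$, it also shows that $|\ell(v(t))|\ge c\chi_0/2$. Thus the solutions with data $a$ and $a+v(0)$ are a fixed positive distance apart in $L^2$ at time $t$. The algorithm returns the same output for both, so it is not $\eps_0$-accurate if $\eps_0$ is small.
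\end{proof}

\section{Conclusions}

Up to logarithmic factors, the defocusing cubic Schr\"odinger equation on the circle can be solved as cheaply as the linear one, for arbitrary times and tolerances and without any regularity beyond an $L^2$ bound. For Sobolev data this determines the joint dependence of the complexity on accuracy and time. In the focusing case that dependence can be exponential.

The construction relies on integrability and gives no information in higher dimensions. Our constants grow rapidly with the mass, the power of the logarithm has not been optimized, and the scheme has not been implemented. The time from which it outperforms time stepping in practice remains to be determined.

\end{document}
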